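\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Fb}{\mathbb F}
\newcommand{\Zb}{\mathbb Z}
\newcommand{\Qb}{\mathbb Q}
\newcommand{\Pb}{\mathbb P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fr}{\mathfrak r}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\divi}{div}

\title[Root numbers and prime conductors]
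{Root numbers and prime conductors of elliptic curves in characteristics $2$ and $3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be any global function field of characteristic $2$ or $3$. We prove that root numbers are equidistributed in the family of all elliptic curves over $K$. The number of curves of discriminant height at most $B$ has order $B^{5/6}$, and half of them have each sign, up to an error $O(B^{3/4+\eps})$. The size of the constant field is unrestricted.

We also prove the analogue over $K$ of the Brumer--McGuinness prediction for the number of elliptic curves of prime conductor. In characteristic three the root numbers of these curves are equidistributed. In characteristic two they are not: over $\Fb_4(t)$, every elliptic curve of prime conductor has root number $-1$.

Both results come from one observation. Once the Hasse invariant is fixed, the discriminant runs through arithmetic progressions whose modulus has half its degree. The Riemann hypothesis gives nothing for one such progression, but enough of them occur for a mean-square estimate to succeed.
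\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $p\in\{2,3\}$ and $q=p^r$. Let $C$ be a smooth projective geometrically connected curve of genus $g$ over $\Fb_q$, and put $K=\Fb_q(C)$. The elliptic curves over $K$ of bounded height were counted asymptotically by Achenjang \cite{Ach}. For $K=\Fb_q(t)$ they were counted exactly by Park \cite{Park}, who refined the work of de Jong \cite{dJ}. One expects half of them to have rank zero and half to have rank one; see \cite{ParkRank}. We prove the parity part of this expectation, namely that the two signs of the functional equation occur equally often.

\medskip

When the discriminant is squarefree, the root number is its M\"obius function times a quadratic symbol. The question therefore meets the parity barrier of sieve theory for the thin sequence $4a^3+27b^2$ \cite{Helfgott,Young}. So does the prediction of Brumer and McGuinness \cite{BM} for the number of curves of prime conductor. Both problems are open over $\Qb$. Bhargava and Shankar \cite[Section~5]{BS5} use twisting to obtain equidistribution in a subfamily of density greater than $55\%$. Merikoski \cite{Mer} counts primes of the form $ax^2+by^3$ under a conjecture on Hecke eigenvalues, and notes that his argument does not obviously extend to root numbers.

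\medskip

Over $\Fb_q(t)$, the rank distribution is known when $q$ tends to infinity before the height does \cite{FLR}. For fixed $q$, the closest work is that of Sawin and Shusterman \cite{SS}. They prove M\"obius cancellation along polynomials, and the quadratic Bateman--Horn conjecture, with uniformity in the coefficients. Their theorems require $q$ to be odd and large in terms of $p$. We know of no earlier unconditional proof that root numbers are equidistributed among all elliptic curves over a fixed global field.

\medskip

Write $\Delta_{\min}(E)$ for the minimal discriminant divisor of $E/K$ and $w(E)$ for its root number. Let $\cE_n$ be the finite set of $K$-isomorphism classes of height $n$, that is, with $\deg\Delta_{\min}(E)=12n$. Its cardinality has order $q^{10n}$ \cite{Ach}. For an effective divisor $D$ on $C$, put
\[
|D|=q^{\deg D},\qquad \varphi(D)=|D|\prod_{v\mid D}\bigl(1-|v|^{-1}\bigr).
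\]
Throughout, $\eps>0$ is arbitrary, and implied constants depend only on $K$ and $\eps$.

\begin{thm}\label{thm:root}
For every $n\geq1$,
\[
\sum_{E\in\cE_n}w(E)=O\bigl(q^{(9+\eps)n}\bigr).
\]
More generally, let $\fr$ be an effective divisor. Let $\Phi$ be a function on $\cE_n$, with $|\Phi|\leq1$, that depends only on the restriction of the minimal Weierstrass model to $\fr$. Then
\[
\sum_{E\in\cE_n}w(E)\Phi(E)=O\bigl(|\fr|^{1/2}q^{(9+\eps)n}\bigr).
\]
\end{thm}

Let $N(K,B)$ count the isomorphism classes with $|\Delta_{\min}(E)|\leq B$, and let $N^{\pm}(K,B)$ count those with $w(E)=\pm1$.

\begin{cor}\label{cor:half}
One has $N^{\pm}(K,B)=\frac12N(K,B)+O(B^{3/4+\eps})$. For $K=\Fb_q(t)$ and $B\in q^{12\Zb_{\geq1}}$,
\[
N^{\pm}(K,B)=\frac{q^9-1}{q^8-q^7}B^{5/6}+O\bigl(B^{3/4+\eps}\bigr).
\]
The elliptic curves over $K$ of odd analytic rank have density $1/2$. For every prime $\ell$, so do those of odd $\ell^\infty$-Selmer corank.
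\end{cor}

Frobenius pullback preserves conductors and root numbers. Every curve of prime conductor is an iterated Frobenius pullback of one with $j\notin K^p$. We therefore let $\cP_N$ be the set of isomorphism classes with $j\notin K^p$ whose conductor is a single place of degree $N$.

\begin{thm}\label{thm:prime}
Let $N>24g$. Then
\[
|\cP_N|=
\begin{cases}
2q^{1-g}\,\dfrac{q^{5N/6}}{N}+O\bigl(q^{(3/4+\eps)N}\bigr),&12\mid N,\\[3mm]
O\bigl(q^{2N/3}\bigr),&12\nmid N.
\end{cases}
\]
If $p=3$, then $\sum_{E\in\cP_N}w(E)=O(q^{(3/4+\eps)N})$. If $p=2$ and $E\in\cP_N$, then $4\mid N$ and
\[
w(E)=-(-1)^{rN/4}.
\]
\end{thm}

Thus there are infinitely many primes that are conductors of elliptic curves over $\Fb_4(t)$, and $L(E,1)=0$ for every such curve. Biases of root numbers peculiar to positive characteristic were first exhibited by Conrad, Conrad and Helfgott \cite{CCH}, in specially constructed one-parameter families.

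\medskip

The count in Theorem~\ref{thm:prime} comes from the full factorization statistics of the discriminant. The \emph{factorization type} of an effective divisor records, for all $d,e\geq1$, the number of places of degree $d$ that occur in it with multiplicity $e$. A \emph{factorization function} is a function of the factorization type, bounded in absolute value by $1$. Let $\cS_n\subset\cE_n$ consist of the semistable curves.

\begin{thm}\label{thm:factor}
For every $n\geq1$ and every factorization function $F$,
\[
\sum_{E\in\cS_n}F\bigl(\Delta_{\min}(E)\bigr)
=2q^{1-g-2n}\sum_{\deg D=12n}F(D)\frac{\varphi(D)}{|D|}+O\bigl(q^{(9+\eps)n}\bigr),
\]
where $D$ runs over effective divisors. If $p=3$ and $F$ is supported on squarefree divisors, then
\[
\sum_{E\in\cS_n}w(E)F\bigl(\Delta_{\min}(E)\bigr)=O\bigl(q^{(9+\eps)n}\bigr).
\]
\end{thm}

\medskip

The proofs use the fact that in characteristics $2$ and $3$ the discriminant is linear in $a_6$. The coefficient of $a_6$ is a power of the Hasse invariant, of degree $6n$. Varying $a_6$ thus gives a progression of degree $12n$ to a modulus of degree $6n$, exactly at the square-root barrier. The other coefficients move the residue class, and two choices give the same class with probability at most $q^{-2n}$. The classical bound for the variance in progressions under the Riemann hypothesis then saves a factor $q^{n}$. Wild root numbers never have to be computed: it is enough to know how many digits of $a_6$ determine them.

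\medskip

The method does not treat characteristic $p\geq5$, and it does not show that curves of rank at least two have density zero. Section~\ref{sec:ranks} discusses both points.

\subsection{Outline of the paper}

Section~\ref{sec:equations} reduces sums over curves to sums over equations and proves a local constancy lemma. Sections~\ref{sec:char3} and \ref{sec:char2} study the discriminant modulo a power of the Hasse invariant in each characteristic. Section~\ref{sec:ray} proves the mean-square estimate. Section~\ref{sec:proofs} deduces the theorems, and Section~\ref{sec:ranks} gives consequences for ranks.

\section{Weierstrass equations and local root numbers}\label{sec:equations}

The finitely many heights $n\leq2g$ can be absorbed in the implied constants, so we assume from now on that $n>2g$. Put $h=|\Pic^0(C)|$.

\subsection{Equations and the Hasse invariant}

Let $L\in\Pic^n(C)$. For $i\geq1$ one has $H^1(C,L^i)=0$, and $V_i=H^0(C,L^i)$ has $q^{in+1-g}$ elements. Because these cohomology groups vanish, every elliptic curve with Hodge bundle $L$ has a global minimal equation
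\[
y^2+a_1xy+a_3y=x^3+a_2x^2+a_4x+a_6,\qquad a_i\in V_i.
\]
The isomorphisms between the curves defined by two such minimal equations are the substitutions
\begin{equation}\label{eq:subst}
x=u^2x'+\rho,\qquad y=u^3y'+u^2\sigma x'+\tau,
\end{equation}
with $u\in\Fb_q^\times$, $\rho\in V_2$, $\sigma\in V_1$ and $\tau\in V_3$. See \cite[Section~4]{dJ} for $\Pb^1$ and \cite[Section~3]{Ach} in general. If $p=3$ we complete the square, so that $a_1=a_3=0$ and $\sigma=\tau=0$.

Let $W_L$ be the resulting space of equations. We write its elements as $a=(A,b,a_6)$, where
\[
\begin{array}{llll}
p=3:&\quad A=a_2,&\quad b=a_4,&\quad\kappa=3,\\
p=2:&\quad A=a_1,&\quad b=(a_2,a_3,a_4),&\quad\kappa=6.
\end{array}
\]
The section $A$ is the Hasse invariant. Let $\cB$ be the set of values of $b$. The standard formulas \cite[Section~III.1]{Sil} reduce to
\begin{equation}\label{eq:disc}
\Delta=\delta(b)-A^\kappa a_6,\qquad c_4^3=A^{2\kappa},\qquad j=A^{2\kappa}/\Delta,
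\end{equation}
where, suppressing the dependence on $A$,
\begin{equation}\label{eq:delta}
\delta(b)=
\begin{cases}
-a_4^3+a_2^2a_4^2,&p=3,\\
a_3^4+a_1^3a_3^3+a_1^4\bigl(a_4^2+a_1a_3a_4+a_2a_3^2\bigr),&p=2.
\end{cases}
\end{equation}
We call an equation \emph{minimal} if $\Delta\neq0$ and it is minimal at every place. We write $E_a$ for the curve defined by $a$.

\begin{lem}\label{lem:mass}
There are $O(q^{9n})$ curves in $\cE_n$ with $j=0$. For every function $f$ on $\cE_n$,
\[
\sum_{\substack{E\in\cE_n\\ j(E)\neq0}}f(E)
=\frac{2q^{10n+2-2g}}{q-1}\sum_{L\in\Pic^n(C)}\frac1{|W_L|}
\sum_{\substack{a\in W_L\ \mathrm{minimal}\\ A\neq0}}f(E_a).
\]
\end{lem}

\begin{proof}
In both characteristics, the number of equations divided by the number of substitutions is $q^{10n+2-2g}/(q-1)$. Apply orbit--stabilizer. The group $\Aut_K(E)$ has order $2$ if $j\neq0$, and order at most $24$ always \cite[Appendix~A]{Sil}. Finally, $j=0$ means $A=0$, which holds for a proportion $O(q^{-n})$ of the equations.
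\end{proof}

For $A\neq0$ put $H=\divi(A)$, so that $\deg\kappa H=6n$. At a place $v\nmid H$ the invariant $c_4$ is a unit, so the equation is minimal with good or multiplicative reduction. If $v$ divides both $H$ and $\Delta$, the equation has cuspidal reduction. Hence an equation is minimal and semistable exactly when $b$ lies in
\[
\cB^\times=\{b\in\cB:\delta(b)\text{ vanishes at no place of }H\}.
\]

\subsection{Local root numbers}

The sign $w(E)$ of the functional equation is the product of the local root numbers $w_v(E)$ \cite{Del}. Each $w_v(E)$ depends only on the Weil--Deligne representation of $E$ at $v$. It equals $-1$ for split multiplicative reduction, and $+1$ for good or nonsplit multiplicative reduction; see \cite[Section~3]{CCH}.

Local constancy of root numbers is well known \cite{Helfgott}. We need an explicit modulus, which the argument of Serre and Tate \cite{ST} provides.

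\begin{lem}\label{lem:local}
Let $a$ and $a'$ be integral Weierstrass equations over $K_v$ with the same coefficients $a_1,\dots,a_4$. Suppose that both discriminants have valuation $k<\infty$ and that $v(a_6-a_6')\geq k$. Then $a$ is minimal if and only if $a'$ is, and $w_v(E_a)=w_v(E_{a'})$.
\end{lem}

\begin{proof}
The case $k=0$ is clear, so let $k>0$. Let $K'/K_v$ be finite, and extend $v$ to it. Suppose that a substitution \eqref{eq:subst} over $\cO_{K'}$ takes $a$ to an integral equation. Then $12v(u)\leq k$. The same substitution takes $a'$ to an equation that differs only in its last coefficient, by $u^{-6}(a_6'-a_6)$. This difference has valuation at least $k/2>0$. The two transformed equations are therefore both integral and have the same reduction.

A minimal equation is obtained from an integral one by a substitution with integral coefficients \cite[Proposition~VII.1.3]{Sil}. Taking $K'=K_v$, and using the symmetry between $a$ and $a'$, proves the first claim.

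Now take $K'/K_v$ Galois such that $E_a$ is semistable over $K'$, and choose a substitution that makes $a$ minimal over $K'$. We obtain models of $E_a$ and $E_{a'}$ with a common special fiber $Y$, which is smooth or nodal. In the new coordinates, an element $\gamma$ of the absolute Galois group of $K_v$ acts by applying $\gamma$ to the coordinates and then making a substitution. That substitution is built from $(u,\rho,\sigma,\tau)$ and its $\gamma$-conjugate, so it is the same for both curves. It relates two minimal equations, so it is invertible over $\cO_{K'}$. Hence the two curves induce the same Galois action on the geometric points of $Y$.

If $Y$ is smooth, reduction identifies both $\ell$-adic Tate modules, for $\ell\neq p$, equivariantly with that of $Y$. If $Y$ is nodal, each curve is the twist of a Tate curve by the character through which Galois permutes the branches at the node. In both cases the Weil--Deligne representations agree.
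\end{proof}

\subsection{Ray classes}

For an effective divisor $\fm\neq0$, let $\Pic_\fm$ be the ray class group modulo $\fm$. Its elements are isomorphism classes of pairs $(\cN,c)$, where $\cN$ is a line bundle and $c$ generates $\cN|_\fm$. An effective divisor $D$ prime to $\fm$ has class $(\cO(D),1)$. The degree-zero subgroup $\Pic^0_\fm$ has order $h\varphi(\fm)/(q-1)$.

For fixed $\cN$, two generators give the same class exactly when they differ by an element of $\Fb_q^\times$. The map $s\mapsto\divi(s)$ is a bijection from
\[
\{s\in H^0(C,\cN):s|_\fm=c\}
\]
onto the effective divisors prime to $\fm$ in the class $(\cN,c)$. By class field theory, a Galois character of conductor at most $\fm$ is a character of $\Pic_\fm$.

\section{Discriminants in characteristic 3}\label{sec:char3}

Let $p=3$, and fix $L$ and $A=a_2\neq0$. Since $A$ is a section of the square of a line bundle, it has a class in $K^\times/K^{\times2}$. Let $\eta$ be the corresponding quadratic character, which may be trivial.

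\begin{prop}\label{prop:char3}
The following statements hold.
\begin{enumerate}[\normalfont(i)]
\item At most $q^{-2n}|\cB|^2$ pairs $(b,b')$ satisfy $\delta(b)\equiv\delta(b')\pmod{\kappa H}$.
\item The conductor of $\eta$ is at most $\kappa H$. If $v\nmid H$ and $v\mid\Delta\neq0$, then $w_v=-\eta(v)$.
\item One has $|\cB^\times|=|\cB|\,\varphi(H)/|H|$. If $b\in\cB^\times$, then $dj/j$ vanishes on $H$, a divisor of degree $2n$.
\item If some place has odd multiplicity in $H$, then $\sum_{b\in\cB^\times}\eta(L^{12},\delta(b))=0$.
\end{enumerate}
\end{prop}

\begin{proof}
The restriction map $V_4\to H^0(L^4|_H)$ is surjective, because $L^4(-H)$ has degree $2n>2g-2$.

(i) Put $z=a_4-a_4'$. Then $\delta(b)-\delta(b')=-z^3+A^2z(a_4+a_4')$. If $v(z)<v(A)$ at some place, this has valuation $3v(z)<3v(A)$. The congruence therefore forces $z$ to vanish on $H$, which holds for a proportion $q^{-2n}$ of the pairs.

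(ii) The character is tame and unramified outside $H$. At a node the cubic reduces to $(x-x_0)^2(x-x_1)$, and the tangent slopes are the square roots of $x_0-x_1$. In characteristic three, $x_0-x_1=-2x_0-x_1=a_2$. So the reduction is split exactly when $\eta(v)=1$.

(iii) Modulo $H$ one has $\delta(b)\equiv-a_4^3$, and the count follows from surjectivity. Trivialize $L$ near a place of $H$. Then $\Delta$ is a unit and $dj/j=-d\Delta/\Delta$. Moreover $d\Delta=d(a_2^2a_4^2)-a_2^3\,da_6$ is divisible by $a_2$.

(iv) Choose local trivializations. Up to a constant sign, $\eta(L^{12},c)$ is the product of the quadratic residue symbols of $c$ at the places where $\eta$ ramifies. These are the places of odd multiplicity in $H$. As $b$ runs over $\cB^\times$, the residues of $a_4$ at these places are independent and uniformly distributed among the nonzero values. Since $\delta(b)\equiv-a_4^3$, the sum vanishes.
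\end{proof}

\section{Discriminants in characteristic 2}\label{sec:char2}

Let $p=2$, and fix $L$ and $A=a_1\neq0$. For $b\in\cB$, let $\eta$ be the quadratic character of the equation $z^2+z=\alpha$, where
\[
\alpha=\frac{a_1a_2+a_3}{a_1^3}\in K.
\]
Here $\eta$ depends on $b$ but not on $a_6$.

\begin{prop}\label{prop:char2}
The following statements hold.
\begin{enumerate}[\normalfont(i)]
\item At most $q^{-2n}|\cB|^2$ pairs $(b,b')$ satisfy $\delta(b)\equiv\delta(b')\pmod{\kappa H}$.
\item The conductor of $\eta$ is at most $\kappa H$. If $v\nmid H$ and $v\mid\Delta\neq0$, then $w_v=-\eta(v)$.
\item One has $|\cB^\times|=|\cB|\,\varphi(H)/|H|$. If $b\in\cB^\times$, then $dj/j$ vanishes on $2H$, a divisor of degree $2n$.
\item If $b\in\cB^\times$, then $\prod_{v\mid\Delta}\eta(v)^{v(\Delta)}=(-1)^{rn}$.
\end{enumerate}
\end{prop}

\begin{proof}
The restriction maps from $V_3$ and $V_4$ to $H$ are surjective, as before.

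(i) Put $z=a_3-a_3'$. Modulo $4H$,
\[
\delta(b)-\delta(b')\equiv z^4+A^3z\bigl(a_3^2+a_3a_3'+a_3'^2\bigr).
\]
If $v(z)<v(A)$ at some place, the right side has valuation $4v(z)<4v(A)$. So $a_3\equiv a_3'\pmod H$, which holds for a proportion $q^{-n}$ of the choices of $a_3'$.

Now fix $b$, $a_2'$ and $a_3'$, and let $z$ be the difference of two values of $a_4'$ that satisfy the congruence. Then $z^2+Aa_3'z\equiv0\pmod{2H}$. If $v(z)<v(A)$, the left side has valuation $2v(z)<2v(A)$. Hence $a_4'$ is determined modulo $H$, which gives a second factor $q^{-n}$.

(ii) The poles of $\alpha$ are bounded by $3H$, so the conductor is at most $4H$. Modulo $v$, the node has $x$-coordinate $x_0=a_3/a_1$, and its tangent cone is $Y^2+a_1XY+(a_2+x_0)X^2$. Putting $Y=a_1zX$ gives $z^2+z=\alpha$. So the reduction is split exactly when $\eta(v)=1$.

(iii) Modulo $H$ one has $\delta(b)\equiv a_3^4$, which gives the count. Trivialize $L$ near a place $v$ of $H$. Then $a_3$ and $\Delta$ are units, and $\Delta=a_3^4+(a_1a_3)^3+a_1^4\beta$ with $\beta$ integral. Therefore
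\begin{equation}\label{eq:dlog}
\frac{dj}{j}=\frac{d\Delta}{\Delta}
=\frac{a_1^2a_3^3\,da_1+a_1^3a_3^2\,da_3+a_1^4\,d\beta}{\Delta},
\end{equation}
which is divisible by $a_1^2$.

(iv) We apply the residue theorem to $\alpha\,dj/j$. Let $k_v$ be the residue field at $v$. If $v\nmid H$, then $\alpha$ is integral and the residue is $v(\Delta)\alpha(v)$. Also $\eta(v)=(-1)^{\Tr_{k_v/\Fb_2}\alpha(v)}$.

If $v\mid H$, then \eqref{eq:dlog} shows that, up to a regular differential,
\[
\alpha\frac{dj}{j}=\frac{(a_1a_2+a_3)a_3^3}{\Delta}\cdot\frac{da_1}{a_1}.
\]
The first factor is congruent to $1$ modulo $v$, so the residue is $v(A)$. Its trace to $\Fb_2$ is $v(A)\,r\deg v$. The traces of all residues sum to zero, and hence
\[
\sum_{v\nmid H}v(\Delta)\Tr_{k_v/\Fb_2}\alpha(v)=r\deg H=rn\quad\text{in }\Fb_2.\qedhere
\]
\end{proof}

\section{Factorization in ray classes}\label{sec:ray}

This section adapts the classical bound for the variance in arithmetic progressions under the Riemann hypothesis. The value of $\eps$ may change from line to line.

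Let $S$ be a set of places of total degree $O(n)$, and fix $0<\theta<1$. There are $O(q^d)$ places of degree $d$. Splitting the sum at $|v|=n$ gives
\begin{equation}\label{eq:smallsum}
\sum_{v\in S}|v|^{-\theta}\ll_\theta n^{1-\theta}.
\end{equation}
The number of effective divisors of degree at most $12n$ supported on $S$ is at most $q^{12\theta n}\prod_{v\in S}(1-|v|^{-\theta})^{-1}$. Taking $\theta$ small, we obtain
\begin{equation}\label{eq:smooth}
\#\{G\geq0:\operatorname{supp}G\subset S,\ \deg G\leq12n\}\ll q^{\eps n}.
\end{equation}

\begin{lem}\label{lem:mult}
Let $f$ be a multiplicative function on effective divisors with $|f|\leq1$. Suppose that $\sum_{\deg v=d}f(v)\ll nq^{d/2}$ for all $d\geq1$. Then, for $0\leq N\leq12n$,
\[
\sum_{\deg D=N}f(D)\ll q^{N/2+\eps n}.
\]
\end{lem}

\begin{proof}
The sum is the coefficient of $u^N$ in $\prod_{\deg v\leq N}(1+y_v)$, where $y_v=\sum_{e\geq1}f(ev)u^{e\deg v}$. Take $|u|=q^{-1/2-\theta}$ with $0<\theta<1/2$. Since $|1+y|\leq\exp(\operatorname{Re}y+|y|^2/2)$, the logarithm of the absolute value of the product is at most
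\[
\sum_{d\leq N}|u|^d\Bigl|\sum_{\deg v=d}f(v)\Bigr|+O_\theta(1)
\ll_\theta\sum_{d\geq1}\min\bigl(q^{d/2},n\bigr)q^{-\theta d}
\ll_\theta n^{1-2\theta}.
\]
Cauchy's estimate bounds the coefficient by $q^{N/2+12\theta n}\exp(O_\theta(n^{1-2\theta}))$. Now take $\theta$ small.
\end{proof}

Let $\fm\neq0$ be effective of degree at most $8n$, and let $\cN$ be a line bundle of degree $N$, with $0\leq N\leq12n$. For a function $f$ on effective divisors and a generator $c$ of $\cN|_\fm$, put
\[
T_f(c)=\sum_{\substack{s\in H^0(C,\cN)\\ s|_\fm=c}}f(\divi s),
\qquad
\overline T_f=\frac{q-1}{h\varphi(\fm)}\sum_{\substack{\deg D=N\\ D\text{ prime to }\fm}}f(D).
\]
For an effective divisor $R$, let $\mu_R(D)$ be the M\"obius function $\mu(D)$ if $D$ is prime to $R$, and $0$ otherwise.

\begin{prop}\label{prop:variance}
If $\deg R\leq12n$ and $F$ is a factorization function, then
\[
\sum_c|T_{\mu_R}(c)|^2\ll q^{N+\eps n},
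\qquad
\sum_c|T_F(c)-\overline T_F|^2\ll q^{N+\eps n},
\]
where $c$ runs over the generators of $\cN|_\fm$.
\end{prop}

\begin{proof}
Extend each character $\chi$ of $\Pic^0_\fm$ to a finite-order character of $\Pic_\fm$, extending the trivial character trivially. Put $\chi(D)=0$ if $D$ meets $\fm$, and let
\[
M_f(\chi)=\sum_{\deg D=N}f(D)\chi(D).
\]
The ray classes of degree $N$ form a coset of $\Pic^0_\fm$. The number $T_f(c)$ is the sum of $f$ over the class $(\cN,c)$, and each class arises from at most $q-1$ generators. Parseval's identity on the coset gives
\begin{align*}
\sum_c|T_f(c)|^2&\leq(q-1)\max_\chi|M_f(\chi)|^2,\\
\sum_c|T_f(c)-\overline T_f|^2&\leq(q-1)\max_{\chi\neq1}|M_f(\chi)|^2.
\end{align*}
It remains to bound the relevant sums $M_f(\chi)$ by $O(q^{N/2+\eps n})$.

Let $\chi\neq1$. By Weil's theorem \cite{Weil}, its $L$-function without the Euler factors at $\fm$ is a polynomial of degree at most $2g-2+\deg\fm$. Its inverse roots have absolute value at most $q^{1/2}$. Hence
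\begin{equation}\label{eq:weil}
\sum_{\deg v=d}\chi(v)\ll nq^{d/2}.
\end{equation}
Omitting the places of $R$ changes this sum by $O(n)$. So Lemma~\ref{lem:mult} applies to $\mu_R\chi$.

For $\chi=1$, the generating series of $\mu_R\chi$ is
\[
Z_C(u)^{-1}\prod_{v\mid\fm+R}\bigl(1-u^{\deg v}\bigr)^{-1},
\]
where $Z_C$ is the zeta function of $C$. The first factor is holomorphic for $|u|<q^{-1/2}$. By \eqref{eq:smallsum}, the product is at most $\exp(O(n^{1/2}))$ there. Cauchy's estimate again gives the required bound.

Finally, consider $F$ and $\chi\neq1$. Choose complex numbers $z_{d,e}$ of absolute value one, for $de\leq N$, and set $z_{d,e}=1$ otherwise. Define a multiplicative function by $f_z(ev)=z_{\deg v,e}\,\chi(v)^e$. By \eqref{eq:weil}, Lemma~\ref{lem:mult} applies to $f_z$, uniformly in $z$. The sum of $\chi$ over the divisors of one factorization type is a Fourier coefficient of $\sum_{\deg D=N}f_z(D)$ as a function of $z$. It therefore satisfies the same bound. The number of types of degree $N$ is at most the coefficient of $x^N$ in $\prod_{d,e\geq1}(1-x^{de})^{-1}$. This product converges for $|x|<1$, so there are $O(q^{\eps n})$ types.
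\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\subsection{Root numbers}

\begin{proof}[Proof of Theorem~\ref{thm:root}]
If $\deg\fr>2n$, the bound is trivial. Assume that $\deg\fr\leq2n$, and fix $L$ and $A\neq0$. Since $|V_6|=q^{6n+1-g}$, Lemma~\ref{lem:mass} reduces the theorem to
\begin{equation}\label{eq:goal}
\sum_{\substack{b\in\cB,\ a_6\in V_6\\ a\ \mathrm{minimal}}}w(E_a)\Phi(E_a)
\ll|\cB|\,|\fr|^{1/2}q^{(5+\eps)n}.
\end{equation}

Put $\fm=\kappa H+\fr$, and let $S$ be its support. When $\Delta\neq0$, there is a unique decomposition
\[
\divi(\Delta)=G+R+D
\]
into effective divisors with disjoint supports, with the following properties. The divisor $G$ is the part supported on $S$, every place of $R$ has multiplicity at least two, and $D$ is squarefree.

Fix $G$ and $R$. We regard $\Delta$ as a section $s$ of
\[
\cN=L^{12}(-G-R),\qquad N=\deg\cN=12n-\deg G-\deg R.
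\]
Then $\divi(s)=D$, and $c=s|_\fm$ generates $\cN|_\fm$. Since $R$ is prime to $\fm$, there is a natural injection
\begin{equation}\label{eq:inject}
\cN|_\fm\hookrightarrow L^{12}|_{\fm+G}.
\end{equation}
Call a pair $(b,c)$ \emph{compatible} if the image of $c$ is congruent to $\delta(b)$ modulo $\kappa H$. For a compatible pair, \eqref{eq:disc} shows that every section $s$ with $s|_\fm=c$ is the discriminant of a unique equation $(A,b,a_6)$. For other pairs, no such section is.

The pair $(b,c)$ determines $A^\kappa a_6$ modulo $\fm+G$. It therefore determines $a_6$ modulo $\fr+G$, and in particular the equation modulo $\fr$. At each $v\in S$, the valuation of $\Delta$ is the multiplicity of $v$ in $G$. By Lemma~\ref{lem:local}, the pair determines whether the equation is minimal, and it determines $w_v$ for all $v\in S$. For minimal equations it also determines $\Phi$.

By part (ii) of Propositions~\ref{prop:char3} and \ref{prop:char2},
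\[
w(E_a)=\prod_{v\in S}w_v(E_a)\cdot\prod_{v\mid R}(-\eta(v))\cdot\eta(D)\,\mu(D).
\]
The character $\eta$ depends only on $(A,b)$, and its conductor is at most $\fm$. Thus $\eta(D)=\eta(\cN,c)$. Every factor except $\mu(D)$ is therefore a function of $(b,c)$. The contribution of $(G,R)$ to \eqref{eq:goal} has the form
\[
\sum_{(b,c)\text{ compatible}}\lambda(b,c)\,T_{\mu_R}(c),\qquad|\lambda(b,c)|\leq1.
\]

Let $\nu(c)$ be the number of $b$ compatible with $c$. If $b$ and $b'$ are compatible with the same $c$, then $\delta(b)\equiv\delta(b')\pmod{\kappa H}$. By \eqref{eq:inject}, each $b$ is compatible with at most $|G|\,|\fr|$ generators. Part (i) of the two propositions gives
\begin{equation}\label{eq:nu}
\sum_c\nu(c)^2\leq|G|\,|\fr|\,q^{-2n}|\cB|^2.
\end{equation}
By Cauchy--Schwarz and Proposition~\ref{prop:variance}, the contribution of $(G,R)$ is
\[
\ll|G|^{1/2}|\fr|^{1/2}q^{-n}|\cB|\cdot q^{N/2+\eps n}
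=|\cB|\,|\fr|^{1/2}|R|^{-1/2}q^{(5+\eps)n}.
\]
This bound is independent of $G$, and by \eqref{eq:smooth} there are $O(q^{\eps n})$ choices of $G$. Each $R$ can be written as $2R_1+3R_2$ with $R_1,R_2$ effective, so
\[
\sum_R|R|^{-1/2}\leq\sum_{\deg R_1\leq6n}|R_1|^{-1}\sum_{R_2}|R_2|^{-3/2}\ll n.
\]
Summing over $G$ and $R$ proves \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:half}]
Sum Theorem~\ref{thm:root} over the heights $n$ with $q^{12n}\leq B$, and recall that $N(K,B)$ has order $B^{5/6}$. For $K=\Fb_q(t)$, \cite[Theorem~1.1]{Park} gives
\[
N(K,B)=2\frac{q^9-1}{q^8-q^7}B^{5/6}+O(B^{1/2}).
\]
By the functional equation, the analytic rank is odd exactly when $w(E)=-1$. Trihan and Yasuda \cite{TY} prove that, for every prime $\ell$ including $p$, the $\ell^\infty$-Selmer corank has the same parity as the analytic rank.
\end{proof}

\subsection{Factorization of the discriminant}

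\begin{proof}[Proof of Theorem~\ref{thm:factor}]
A semistable curve with $j=0$ has height zero, so we may apply Lemma~\ref{lem:mass}. Fix $L$ and $A\neq0$, and put $\fm=\kappa H$ and $\cN=L^{12}$. The minimal semistable equations contribute
\[
\sum_{b\in\cB^\times}\sum_{a_6\in V_6}F(\divi\Delta)=\sum_{b\in\cB^\times}T_F(\delta(b)).
\]
Apply Cauchy--Schwarz, Proposition~\ref{prop:variance}, and \eqref{eq:nu} with $G=\fr=0$. This gives
\begin{equation}\label{eq:L1}
\sum_{b\in\cB^\times}\bigl|T_F(\delta(b))-\overline T_F\bigr|\ll|\cB|\,q^{(5+\eps)n}.
\end{equation}
In Lemma~\ref{lem:mass}, this error contributes $O(q^{(9+\eps)n})$.

By part (iii) of Propositions~\ref{prop:char3} and \ref{prop:char2}, one has $|\cB^\times|=|\cB|\varphi(\fm)q^{-6n}$. Hence
\[
|\cB^\times|\,\overline T_F=\frac{(q-1)|\cB|}{hq^{6n}}\sum_{\substack{\deg D=12n\\ D\text{ prime to }H}}F(D).
\]
The main term in Lemma~\ref{lem:mass} is therefore
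\[
\frac{2q^{1-g-2n}}{h}\sum_{L\in\Pic^n(C)}\ \sum_{\deg D=12n}F(D)\,\pi_L(D),
\]
where $\pi_L(D)$ is the proportion of $A\in V_{6/\kappa}$ that vanish at no place of $D$.

By Riemann--Roch, every line bundle of degree $d$ has $q^{d+1-g}+O(1)$ sections. Use inclusion--exclusion over the squarefree divisors of $D$, of which there are $O(q^{\eps n})$ by \eqref{eq:smooth}. This gives
\[
\pi_L(D)=\frac{\varphi(D)}{|D|}+O\bigl(q^{(\eps-1)n}\bigr).
\]
There are $O(q^{12n})$ divisors $D$, so the first formula follows.

Now let $p=3$, and let $F$ be supported on squarefree divisors. For squarefree $D=\divi\Delta$ prime to $H$, one has $w(E_a)=\mu(D)\eta(D)$. The contribution of $A$ is thus
\[
\sum_{b\in\cB^\times}\eta(L^{12},\delta(b))\,T_{\mu F}(\delta(b)).
\]
By \eqref{eq:L1} for the factorization function $\mu F$, we may replace $T_{\mu F}(\delta(b))$ by $\overline T_{\mu F}$. The resulting sum vanishes by Proposition~\ref{prop:char3}(iv), unless $H$ is twice an effective divisor of degree $n$. Only $O(q^n)$ of the $q^{2n+1-g}$ sections $A$ have this form, and they contribute $O(q^{9n})$ trivially.
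\end{proof}

\subsection{Prime conductors}

Over $\Qb$, Mestre and Oesterl\'e \cite{MO} showed that prime conductor almost always forces prime discriminant. We need a counting version over $K$.

\begin{lem}\label{lem:powers}
Let $N>24g$. If $E\in\cP_N$ has conductor $P$, then $\Delta_{\min}(E)=mP$ with $m\leq5$ and $p\nmid m$. The number of $E\in\cP_N$ with $m\geq2$ is $O(q^{2N/3})$.
\end{lem}

\begin{proof}
The curve is semistable of height $n=mN/12>2g$. The differential $dj/j$ is nonzero because $j\notin K^p$. By part (iii) of Propositions~\ref{prop:char3} and \ref{prop:char2}, it vanishes on a divisor of degree $2n$. Its only possible pole is a simple pole at $P$, with residue $-m$. If $p\mid m$, it is regular, and then $2n\leq2g-2$, a contradiction. Thus $p\nmid m$ and $2n\leq N+2g-2$. It follows that $m<7$, and $m\neq6$ since $p\mid6$.

Fix $m\in\{2,3,4,5\}$ prime to $p$. The Galois module $E[m]$ is unramified at the good places. It is also unramified at $P$, because the Tate parameter has valuation $m$. The field $K$ has only finitely many unramified extensions of bounded degree, so there are finitely many possibilities for $E[m]$.

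For each of them, $E$ gives a $K$-point on the corresponding twist of the modular curve of full level $m$. Its geometric components have genus zero, and have degree
\[
d_m=6,\ 12,\ 24,\ 60\qquad(m=2,3,4,5)
\]
over the $j$-line \cite{KM}. A component with a $K$-point is isomorphic to $\Pb^1_K$. So $j(E)=J(x)$, where $x\in\Pb^1(K)$ and $J$ belongs to a fixed finite set of rational functions of degree $d_m$ over $K$.

Write $\deg x$ for the degree of $x$ as a map from $C$ to $\Pb^1$. Then $\deg J(x)=d_m\deg x+O(1)$, while $\deg j(E)=mN$. There are $O(q^{2T})$ points $x$ with $\deg x\leq T$. Hence $j(E)$ takes $O(q^{2mN/d_m})$ values, and $2m/d_m\leq2/3$.

Finally, two semistable curves with the same nonzero $j$-invariant differ by an everywhere unramified quadratic twist. There are finitely many such twists.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:prime}]
By Lemma~\ref{lem:powers}, the estimates need only be proved for the curves whose minimal discriminant is a single place. Such a curve is semistable, has $j\notin K^p$, and has $N=12n$.

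Apply Theorem~\ref{thm:factor} with $F$ the indicator function of places of degree $N$. There are $q^N/N+O(q^{N/2})$ such places, and each has $\varphi(D)/|D|=1-q^{-N}$. This proves the formula for $|\cP_N|$. For $p=3$, the second part of Theorem~\ref{thm:factor} bounds the sum of the root numbers.

Let $p=2$ and $E\in\cP_N$. Then $m$ is odd and $12n=mN$, so $4\mid N$ and $n\equiv N/4\pmod2$. Proposition~\ref{prop:char2}(ii) and (iv) give
\[
w(E)=-\eta(P)=-\eta(P)^m=-(-1)^{rn}=-(-1)^{rN/4}.\qedhere
\]
\end{proof}

\section{Ranks and the remaining characteristics}\label{sec:ranks}

\subsection{Consequences for ranks}

Corollary~\ref{cor:half} shows that the lower limit of the average analytic rank over $K$ is at least $1/2$. It also reduces the conjecture that analytic ranks $0$ and $1$ each have density $1/2$ to the statement that analytic rank at least two has density zero.

The corollary also supplies, for the full family, the root number hypothesis in an argument of Bhargava and Shankar \cite[Theorem~41 of the arXiv version]{BS3}. Let $\Sigma$ be the upper limit of the average of $|\Sel_3(E)|$, with weights $1/|\Aut_K(E)|$. Let $s$ be the $3^\infty$-Selmer corank, so that $|\Sel_3(E)|\geq3^s$ and the rank is at most $s$. One has
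\[
3^s\geq4s+(-1)^s,\qquad 3^s\geq6+3(-1)^s-8\cdot\mathbf 1_{s=0}.
\]
The average of $(-1)^s$ tends to zero. Hence the upper limit of the average rank is at most $\Sigma/4$, and the curves with $s=0$ have lower density at least $(6-\Sigma)/8$. These curves have rank zero and finite $3$-primary Tate--Shafarevich group, so they satisfy the Birch and Swinnerton-Dyer conjecture \cite{KT}.

For $K=\Fb_q(t)$, de Jong \cite{dJ} proves that $\Sigma\leq4+o(1)$ as $q\to\infty$. In characteristics $2$ and $3$, the average rank is therefore at most $1+o(1)$. At least a proportion $1/4-o(1)$ of all curves have rank zero and satisfy that conjecture.

\subsection{Characteristic at least five}

For $p\geq5$, the discriminant $-16(4a_4^3+27a_6^2)$ is quadratic in $a_6$. With $a_4$ fixed and generic, it is a constant times the norm of an element of a quadratic order whose class group has about $q^{6n}$ elements. These elements again have degree $12n$, so the problem again lies at the square-root barrier. They all belong to the principal class, however, and no coefficient is left to move that class. The mean-square argument then gives nothing beyond the trivial bound. We leave this case open.

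\end{document}
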